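\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{ques*}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\newcommand{\cube}{\{-1,1\}}

\title[On Colorings and Robust Learning of PTFs]{On Colorings and Robust Learning of Polynomial Threshold Functions on the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A degree-$d$ polynomial threshold function (PTF) is a function $f=\sgn(p)$ on $\cube^n$, where $p$ is a polynomial of degree at most $d$. We consider learning $f$ from uniformly random examples after an adversary has replaced an $\eta$ fraction of them. For $d\ge2$, the best dimension-free error known to be attainable in polynomial time, due to Diakonikolas and Kane, tends to zero like an inverse Ackermann function of $1/\eta$. We give a polynomial-time algorithm with error $O(\eta^{1-c})$, for every fixed $d$ and $c>0$. Error $\Omega(\eta)$ is unavoidable, so the exponent is optimal up to $c$. The proof covers the hypercube by small subcubes obtained from random colorings of the variables, and removes outliers by linear algebra inside these subcubes.
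\end{abstract}
\maketitle

\section{Introduction}

A learning algorithm for a boolean function $f:\cube^n\to\cube$ is judged by the \emph{error} of its hypothesis $H$,
$$\err(H):=\Pr_{x\sim\cube^n}[H(x)\ne f(x)].$$
This paper is about how small the error can be made when part of the data is wrong. An \emph{$\eta$-corrupted sample} of size $M$ is produced as follows. First $M$ independent uniform points $x$ are labeled by $f(x)$. An adversary then inspects them and replaces up to $\eta M$ of the labeled points by arbitrary ones.\footnote{This is known as strong contamination or nasty noise \cite{BEK}. Up to a constant factor in $\eta$, it includes malicious noise and adversarial label noise.} The adversary can erase all evidence of a set of measure about $\eta/2$, so error $\Omega(\eta)$ is unavoidable in general.

Our targets are \emph{polynomial threshold functions} (PTFs),
$$f(x)=\sgn(p(x_1,\dots,x_n)),\qquad \deg p\le d,$$
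with $d$ fixed. Without noise they can be learned by linear programming. With noise, polynomial-time methods that ignore the distribution give error bounds that grow with $n$ \cite{KL}. Under label noise, polynomial regression \cite{KKMS} reaches error $\eta+\epsilon$. However, even with the optimal influence bound $O(d\sqrt n)$ \cite{OAI}, it takes time $n^{O(d^2/\epsilon^2)}$.

More is known in two neighboring settings. For Gaussian examples, Diakonikolas, Kane and Stewart \cite{DKS} obtained error $\eta^{\Omega(1/d)}$ in polynomial time. Diakonikolas, Kane, Kontonis, Liu and Zarifis \cite{DKKLZ} improved this to $O(\eta^{1-c})$ for every $c>0$. Both proofs rely on Gaussian anti-concentration, which fails on the hypercube. For halfspaces ($d=1$) on the hypercube, Chandrasekaran, Klivans, Stavropoulos and Vasilyan \cite{CKSV} obtained error $\eta^{\Omega(1)}$ in fully polynomial time, improving on \cite{DDFS}. These results leave the following question open.

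\begin{ques*}
For fixed $d\ge2$, can degree-$d$ PTFs on the hypercube be learned from an $\eta$-corrupted sample in time $\poly(n,1/\eta)$, with error $\eta^{\Omega(1)}$?
\end{ques*}

The strongest previous result that we know of is the following \cite{DK}.

\begin{thm*}[Diakonikolas--Kane, 2019]
There is a function $\kappa(\epsilon,d)>0$ such that degree-$d$ PTFs on the hypercube can be learned to error $\epsilon$ in time $\poly(n^d,1/\epsilon)$ at noise rate $\kappa(\epsilon,d)$.
\end{thm*}

Their $1/\kappa$ comes from a robust version of Chow's theorem, and grows like $\mathrm{Ackermann}(d+O(1),1/\epsilon)$. We answer the question by a different route, with a nearly optimal exponent.

\begin{thm}\label{learn}
For all integers $d,k\ge1$ there are a constant $C=C(d,k)$ and a randomized algorithm with the following property. Given $0<\eta\le1/4$ and an $\eta$-corrupted sample from a degree-$d$ PTF on $\cube^n$, it uses at most $C(n^{kd}/\eta)^{O(1)}$ examples and time, and with probability at least $9/10$ outputs a hypothesis $H$ with
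$$\err(H)\le C\,\eta^{1-\frac1{2k}}\ln^C(1/\eta).$$
\end{thm}

Taking $k>1/(2c)$ gives error $O(\eta^{1-c})$, as in the Gaussian case. To our knowledge this exponent is new even for halfspaces. The hypothesis $H$ is a circuit with $\poly\log(1/\eta)$ gates whose inputs are PTFs of degree at most $2kd$.\footnote{In particular $H$ need not be a PTF, whereas the hypothesis of \cite{DK} is one.}

The algorithm repeatedly labels the points on which a fitted polynomial is large, and then continues on the rest. The difficulty is that, on the remaining region, $p$ may take enormous values at a few points. If the adversary flips the labels of these points, then $p$ itself has a large convex loss. Classical outlier removal \cite{BFKV,DV} deals with such points, but loses a factor polynomial in the dimension.

To avoid this loss we use a covering argument, loosely analogous to the randomized covering lemma that Kim, Maldonado and Wellens \cite{KMW} used to bound the influence of quadratic threshold functions. They color the variables, prove a bound on each piece cut out by the coloring, where the polynomial becomes simple, and average over a random cover. Their pieces leave one color class free, which makes a quadratic linear. Our pieces keep one free sign for each color class. With polylogarithmically many colors, the restriction of $p$ then has only polylogarithmically many coefficients, so losses polynomial in the dimension become harmless.

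This gives two results. Write $\mu$ for the uniform measure on $\cube^n$. The first says that a polynomial has few scales of non-negligible measure.

\begin{thm}\label{scales}
Let $\deg p\le d$ and $0<\beta\le1/4$. Let $E_1,\dots,E_r\subseteq\cube^n$ each have measure at least $\beta$. Suppose that $|p(x)|\ge2|p(x')|>0$ whenever $x\in E_a$, $x'\in E_b$ and $a<b$. Then $r=O_d(\ln^{6d}(1/\beta))$.
\end{thm}

The second gives a test that removes the outliers of an arbitrary set. The test does not know $p$, yet it controls the moments of $p$ by a single quantile.

\begin{thm}\label{test}
Fix $d,k\ge1$. For $0<\zeta\le\delta\le1/4$, put $\Lambda=C\ln^C(1/\delta)$, with $C=C(d,k)$ sufficiently large. There is a randomized test which, given a point $x$ and a membership oracle for $Y\subseteq\cube^n$, runs in time $C(n/\zeta)^{O(1)}$ and accepts only points of $Y$. For uniformly random $x$ it has the following properties.
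\begin{enumerate}
\item[(i)] $\Pr[x\in Y\text{ and }x\text{ is rejected}]\le\Lambda\delta$.
\item[(ii)] If $\deg p\le d$, $s>0$ and $\mu(Y\cap\{|p|>s\})\le\delta$, then there is a number $s^*$ such that $\Pr[x\text{ is accepted and }|p(x)|>s^*]\le\zeta$ and
$$\E\big[p(x)^{2k}\,\mathbf 1\{x\text{ is accepted and }|p(x)|\le s^*\}\big]\le s^{2k}\big(\mu(Y)+\Lambda\delta\big).$$
\end{enumerate}
\end{thm}

The loss $\Lambda$ depends on neither $n$ nor $\zeta$. Thus $\zeta$ can be made smaller than the reciprocal of the sample size, at a cost in running time only.

Several other ingredients have earlier sources. Random partitions of the variables go back to Peres \cite{Peres}. The subcubes we use, and their analysis by hypercontractivity, appear in work on local decoding \cite{BSS,ABPSS}. Lemma \ref{spanner} is the barycentric spanner of \cite{AK}. Labeling a confident region and recursing is the strategy of \cite{BFKV,DKKLZ}, and Lemma \ref{trim} is a variant of the spectral filters of \cite{KLS,GSSV}.

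Theorems \ref{scales} and \ref{test} are proved in Section \ref{bounds}. Section \ref{learning} contains the algorithm, the proof of Theorem \ref{learn}, and some remaining questions. Standard facts are collected in the appendices.

\section{Outlier bounds for polynomials on subsets of the cube}\label{bounds}

\subsection{Preliminaries}
Norms of functions are taken with respect to $\mu$. Implied constants may depend on $d$ and $k$, except for those in the exponents of running times and sample sizes.

\begin{defn}
For $\sigma\in\cube^m$, let $\phi(\sigma)$ be the vector of all multilinear monomials of degree at most $d$ in $\sigma$. Its length is denoted by $N(m)$, so $N(m)\le(m+1)^d$.
\end{defn}

\begin{defn}
Given a coloring $h:[n]\to[m]$ and a point $x\in\cube^n$, put
$$x^\sigma:=(x_1\sigma_{h(1)},\dots,x_n\sigma_{h(n)}),\qquad\sigma\in\cube^m.$$
These points form the \emph{subcube through $x$}. For uniformly random $h$ and $\sigma$, let $P_mg(x):=\E_{h,\sigma}[g(x^\sigma)]$.
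\end{defn}

Substituting $x^\sigma$ does not raise degrees. Also, if $\sigma$ is fixed and $h$ is random, then the signs $\sigma_{h(i)}$ are independent. With $T_\rho$ the noise operator of Appendix \ref{fourier}, this gives the following.

\begin{fact}\label{restrict}
If $\deg p\le d$, then for fixed $x$ and $h$ the value $p(x^\sigma)$ is a linear function of $\phi(\sigma)$. Moreover $P_m=\E_\rho T_\rho$, where $\rho$ is the average of $m$ independent uniform signs.
\end{fact}

Inside a subcube we need only two facts from linear algebra.

\begin{lem}\label{localscales}
Let $g$ have degree at most $d$ on $\cube^m$, and suppose that $|g(\sigma_{a+1})|\ge2|g(\sigma_a)|>0$ for $1\le a<r$. Then $r\le N(m)^3$.
\end{lem}

\begin{proof}
Write $N=N(m)$. Suppose that $\phi(\sigma_b)$ lies in the span of $\phi(\sigma_1),\dots,\phi(\sigma_a)$. Expand it in a basis chosen among these vectors. Cramer's rule, applied to a nonsingular minor with entries $\pm1$, bounds each coefficient by $N!$. Hence
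$$|g(\sigma_b)|\le N\cdot N!\,|g(\sigma_a)|<2^{N^2}|g(\sigma_a)|,$$
and so $b<a+N^2$. It follows that $\phi(\sigma_1),\phi(\sigma_{1+N^2}),\phi(\sigma_{1+2N^2}),\dots$ are linearly independent. There are at most $N$ of them.
\end{proof}

\begin{lem}\label{spanner}
In any finite list of vectors $v_a\in\mathbb R^N$, all but at most $N$ can be written as $v_a=\sum_{b\ne a}c_bv_b$ with $\sum_b|c_b|\le N$.
\end{lem}

\begin{proof}
Choose from the list a basis of its span that has the largest volume, and expand any other $v_a$ in this basis. Exchanging $v_b$ for $v_a$ multiplies the volume by $|c_b|$, so $|c_b|\le1$.
\end{proof}

\subsection{Proof of Main Theorems}
The next lemma carries information from the subcubes to the whole cube.

\begin{lem}[Subcube Covering Lemma]\label{cover}\leavevmode
\begin{enumerate}
\item[(a)] If $\mu(E)\ge\beta>0$ and $m\ge2\ln^2(1/\beta)$, then for uniformly random $x$ and $h$, the subcube through $x$ meets $E$ with probability at least $1/6$.
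\item[(b)] If $0\le g\le1$, $\E g\le a$ with $0<a<1$, $r\ge2$ and $m\ge4r\ln(1/a)$, then $\|P_mg\|_r\le\sqrt2\,a$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $b=\mu(E)$, and let $X$ be the fraction of $\sigma$ with $x^\sigma\in E$. Then $\E X=b$ and $\E X^2=\langle\mathbf 1_E,P_m\mathbf 1_E\rangle$. By Facts \ref{restrict}, \ref{hyper} and \ref{mgf},
$$\E X^2\le\E_\rho b^{2/(1+|\rho|)}\le b^2\,\E_\rho e^{2|\rho|\ln(1/b)}\le2b^2e^{2\ln^2(1/b)/m}\le2e\,b^2.$$
Therefore $\Pr[X>0]\ge(\E X)^2/\E X^2\ge1/6$.

(b) Since $0\le g\le1$, we have $\|g\|_u\le a^{1/u}$ for all $u\ge1$. The same three facts give
$$\|P_mg\|_r\le\E_\rho\|g\|_{1+\rho^2(r-1)}\le\E_\rho a^{1-\rho^2r}=a\,\E_\rho e^{\rho^2r\ln(1/a)}\le\sqrt2\,a.\qedhere$$
\end{proof}

\subsection*{Proof of Theorem \ref{scales}}
Take $m=\lceil2\ln^2(1/\beta)\rceil$. By Lemma \ref{cover}(a), some subcube meets at least $r/6$ of the sets $E_a$. Choose one point of the subcube from each set that it meets, and apply Lemma \ref{localscales} to $\sigma\mapsto p(x^\sigma)$. This gives $r\le6N(m)^3$. \qed

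\subsection*{Proof of Theorem \ref{test}}
For $i\ge0$ put
$$a_i=\delta^{2^i},\qquad t_i=\lfloor1/(4a_i)\rfloor,\qquad r_i=\lceil2\ln(1/a_i)\rceil.$$
Let $m_i$ be the least power of two that is at least $4r_i\ln(1/a_i)$, and let $N_i=N(m_i)$.

We define a sequence of tests. Test $0$ accepts $x$ exactly when $x\in Y$. Test $i+1$ runs Test $i$ on $x$, and also performs the following \emph{check} $r_i$ times independently.
\begin{quote}
Draw $h:[n]\to[m_i]$ and $\sigma_1,\dots,\sigma_{t_i}\in\cube^{m_i}$ uniformly. Run Test $i$ on each $x^{\sigma_b}$, with fresh randomness, and let $B$ be the set of accepted indices $b$. The check passes if there are real numbers $c_b$ with
\begin{equation}\label{check}
\phi(1,\dots,1)=\sum_{b\in B}c_b\,\phi(\sigma_b),\qquad\sum_{b\in B}|c_b|\le N_i.
\end{equation}
\end{quote}
Test $i+1$ accepts if Test $i$ accepted $x$ and all the checks pass. The test of the theorem is Test $J$, where $J$ is least with $a_J\le\zeta$.

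\emph{Running time.} Deciding \eqref{check} is a linear program. Test $i+1$ calls Test $i$ at most $1+r_it_i\le a_i^{-2}$ times. Since $\prod_{i<J}a_i^{-2}\le a_J^{-2}\le\zeta^{-4}$, the running time is as claimed.

\emph{Rejections.} Consider one check, made on a uniform point $x$. We can generate it as follows. Draw $w\in\cube^n$ and $\tau_0,\dots,\tau_{t_i}\in\cube^{m_i}$ uniformly, and set $x=w^{\tau_0}$ and $\sigma_b=\tau_0\tau_b$, the product being coordinatewise. Then $x^{\sigma_b}=w^{\tau_b}$. After coordinatewise multiplication by $\phi(\tau_0)$, the equation in \eqref{check} becomes $\phi(\tau_0)=\sum_{b\in B}c_b\phi(\tau_b)$.

The indices $0,\dots,t_i$, together with the outcomes of Test $i$ at the points $w^{\tau_b}$, are now exchangeable. By Lemma \ref{spanner}, at most $N_i$ accepted indices lack such a representation by the other accepted indices. So the probability that Test $i$ accepts $x$ and this check fails is at most $N_i/(t_i+1)\le4N_ia_i$. Summing over checks and levels,
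\begin{equation}\label{rej}
\Pr[x\in Y\text{ and }x\text{ is rejected}]\le4\sum_{i\ge0}r_iN_ia_i.
\end{equation}

\emph{Tails.} Let $p$ and $s$ be as in (ii). Put $s_0=s$ and $s_{i+1}=N_is_i$, and define
$$g_i(x)=\Pr[\text{Test $i$ accepts }x]\cdot\mathbf 1\{|p(x)|>s_i\}.$$
We claim that $\E g_i\le a_i$. For $i=0$ this is the hypothesis.

Suppose that it holds for $i$, and fix $x$ with $|p(x)|>s_{i+1}$. If a check passes, then $p(x)=\sum_{b\in B}c_b\,p(x^{\sigma_b})$ by Fact \ref{restrict}. Hence some accepted point $x^{\sigma_b}$ has $|p(x^{\sigma_b})|>s_i$. By a union bound, this has probability at most $t_iP_{m_i}g_i(x)$. The checks are independent given $x$, so Lemma \ref{cover}(b) yields
$$\E g_{i+1}\le\big(t_i\|P_{m_i}g_i\|_{r_i}\big)^{r_i}\le(\sqrt2/4)^{r_i}\le e^{-r_i}\le a_{i+1}.$$
This proves the claim.

Take $s^*=s_J$. The first assertion of (ii) is $\E g_J\le\zeta$. For $i\le J$, Test $J$ accepts each point with probability no greater than Test $i$ does. Splitting the range of $|p|$ at $s_0,\dots,s_J$, we see that the expectation in (ii) is at most
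\begin{equation}\label{mom}
s^{2k}\Big(\mu(Y)+\sum_{i\ge0}(N_0\cdots N_i)^{2k}a_i\Big).
\end{equation}

It remains to bound the sums in \eqref{rej} and \eqref{mom}. With $\lambda=\ln(1/\delta)>1$ we have $r_i=O(2^i\lambda)$ and $N_i=O((2^i\lambda)^{2d})$. The $i$th term of either sum is therefore at most
$$\delta\exp\Big(O\big((i+1)(i+1+\ln\lambda)\big)-(2^i-1)\lambda\Big).$$
The term $i=0$ is $O(\delta\lambda^{O(1)})$, and the other terms add up to $O(\delta)$. This proves (i) and (ii). \qed

\section{Learning from corrupted examples}\label{learning}

Fix $d$ and $k$. We may assume that $\eta$ is smaller than any constant depending on them. By increasing $\eta$ by a bounded factor, we may also assume that $\eta^{1/(2k)}$ is a power of $1/2$. By Lemma \ref{weights}, the target is $f=\sgn(p)$ with $1\le|p|\le W$ on the cube, where $W=N(n)\cdot N(n)!$.

Choose an integer $L=O(\ln^{O(1)}(1/\eta))$ that is at least each of the following: $200\ln(1/\eta)$, the bound of Theorem \ref{scales} for $\beta=\eta$, and the value of $\Lambda$ in Theorem \ref{test} for $\delta=\eta$. Put
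$$V=2L^{12}\eta^{1-\frac1{2k}}.$$

Let $\mathcal C$ be the class of sets decided by circuits with at most $L^6$ nodes, each node being a PTF of degree at most $2kd$ in $x$, a negation, or a binary AND or OR. Every subset of the cube to which we apply uniform convergence below belongs to $\mathcal C$. By Lemma \ref{vc}, there is an $M=O((n^{kd}/\eta)^{O(1)})$, with $M\ge\eta^{-3}$, such that $M$ uniform points estimate the measures of all sets in $\mathcal C$ to within $\eta$, except with probability $L^{-6}$.

Let $S$ be the corrupted sample, of size $M$. Write $\E_S$ for the average over $(x,y)\in S$, and $\nu(E)=\E_S[\mathbf 1_E(x)]$. At most $\eta M$ examples have $y\ne f(x)$. Except with probability $L^{-6}$,
\begin{equation}\label{transfer}
|\nu(E)-\mu(E)|\le2\eta\qquad\text{for all }E\in\mathcal C.
\end{equation}
We assume \eqref{transfer} from now on.

We will apply Theorem \ref{test} many times in succession, and nesting the tests would be too slow. The following lemma replaces the outcome of a test by one polynomial inequality. It also controls $p$ at the corrupted points.

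\begin{lem}[Trimming Lemma]\label{trim}
Let $Y\subseteq\cube^n$, let $z\ge\max(\nu(Y),\eta)$, and let $U$ be a list of at most $M$ points. In polynomial time, and without knowing $p$, one can find a polynomial $Q$ of degree at most $2kd$ such that $Y'=Y\cap\{Q\le1/2\}$ satisfies:
\begin{enumerate}
\item[(a)] at most $4zM/L^2$ points of $U$ have $Q>1/2$;
\item[(b)] for every $u>0$,
$$\nu(Y'\cap\{|p|\ge u\})\le\frac4{u^{2k}}\Big(\frac{L^2}M\sum_{x\in U}p(x)^{2k}+\eta\Big).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi(x)$ be the vector of multilinear monomials of degree at most $kd$. For a positive semidefinite matrix $A$, put $Q_A=\psi^TA\psi$ and
$$\Phi(A)=\frac{L^2}M\sum_{x\in U}Q_A(x)+\E_S\big[\mathbf 1_Y(1-Q_A)_+\big]+\frac{\eta}{W^{2k}}\tr A.$$
This function is convex. Since $\Phi(0)\le1$, its minimum is attained where $\tr A\le W^{2k}/\eta$, and this bound has polynomially many bits. The ellipsoid method \cite{GLS} therefore finds, in polynomial time, an $A$ whose value is within $1/(4M)$ of the minimum.\footnote{If the returned matrix is slightly infeasible, add a small multiple of the identity.} Take $Q=Q_A$.

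We have $\Phi(A)\le\Phi(0)+1/(4M)\le2z$, and all three terms of $\Phi$ are nonnegative. This gives (a).

For (b), let $v$ be the coefficient vector of $p^k$, so that $\|v\|^2=\E p^{2k}\le W^{2k}$. Replacing $A$ by $A+u^{-2k}vv^T$ adds $(p/u)^{2k}$ to $Q_A$. The first and third terms of $\Phi$ grow by at most
$$\Delta=u^{-2k}\Big(\frac{L^2}M\sum_{x\in U}p(x)^{2k}+\eta\Big)$$
in total. The second term drops by at least $\alpha/2$, where $\alpha=\nu(Y'\cap\{|p|\ge u\})$. Hence $\alpha/2\le\Delta+1/(4M)$. Either $\alpha=0$ or $\alpha\ge1/M$, and in both cases $\alpha\le4\Delta$.
\end{proof}

The algorithm maintains the set $Z$ on which $H$ is not yet defined, starting from $Z=\cube^n$. While $z:=\nu(Z)>L^4V$, it performs a \emph{phase}. The phase sets $\delta=z/L^3$ and $Y_0=Z$, and runs the following \emph{round} for $j=0,\dots,3L-1$.
\begin{enumerate}
\item Draw $M$ fresh uniform points. Run the test of Theorem \ref{test} on each of them, for the set $Y_j$ and the parameters $\delta$ and $\zeta=1/(ML^6)$. Let $U_j$ be the list of accepted points.
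\item Apply Lemma \ref{trim} to $Y_j$, $z$ and $U_j$, and call the resulting set $Y_{j+1}$.
\item By linear programming, look for a polynomial $q$ of degree at most $d$ with
\begin{equation}\label{lp}
\E_S\big[\mathbf 1_{Y_{j+1}}(-yq)_+\big]\le V,\qquad\E_S\big[\mathbf 1_{Y_{j+1}}\min(yq,1)\big]\ge\delta/2.
\end{equation}
If there is one, put $G=Y_{j+1}\cap\{|q|\ge1/(4L^3)\}$. Define $H=\sgn(q)$ on $G$, remove $G$ from $Z$, and end the phase.
\end{enumerate}
If no round of a phase finds a polynomial $q$, the algorithm fails. Once $z\le L^4V$, it sets $H=1$ on $Z$ and stops. Note that $\delta>LV\ge200\eta$ in every phase.

\subsection*{Proof of Theorem \ref{learn}}
\emph{Progress.} Suppose that a round finds $q$. On $Y_{j+1}$ we have $\min(yq,1)\le\mathbf 1_G+1/(4L^3)$. The second constraint in \eqref{lp} then gives
$$\nu(G)\ge\frac\delta2-\frac z{4L^3}=\frac z{4L^3}.$$
So there are at most $4L^3\ln(1/\eta)+1\le L^4$ phases, and at most $3L^5$ rounds. Each round adds a bounded number of nodes to the circuits describing our sets. Hence these sets lie in $\mathcal C$, and membership in them can be decided in polynomial time. The total running time is $O((n^{kd}/\eta)^{O(1)})$.

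\emph{Error.} By the first constraint in \eqref{lp}, at most $4L^3VM$ examples have $x\in G$ and $y\ne\sgn q(x)$. If the algorithm does not fail, then $H$ disagrees with at most a $4L^7V+L^4V$ fraction of the labels. Allowing for the wrong labels and using \eqref{transfer},
$$\err(H)\le4L^7V+L^4V+3\eta\le2L^{20}\eta^{1-\frac1{2k}}.$$
This is the required bound. It remains to show that the algorithm is unlikely to fail.

\emph{Typical rounds.} Within a phase, let $s_j$ be the least $s\ge1$ with $\mu(Y_j\cap\{|p|>s\})\le\delta$. Call round $j$ \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] The fresh points estimate the measure of every set in $\mathcal C$ to within $\eta$.
\item[(T2)] At most $(L\delta+\eta)M$ of them lie in $Y_j$ and are rejected.
\item[(T3)] $\frac1M\sum_{x\in U_j}p(x)^{2k}\le2L^6z\,s_j^{2k}$.
\end{enumerate}
Condition on everything before the round. Then (T1) fails with probability at most $L^{-6}$. So does (T2), by Theorem \ref{test}(i) and Hoeffding's inequality.

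For (T3), apply Theorem \ref{test}(ii) with $s=s_j$, noting that $\mu(Y_j)+L\delta\le2z$. The probability that some accepted point has $|p|>s^*$ is at most $M\zeta=L^{-6}$. By Markov's inequality, the other accepted points violate (T3) with probability at most $L^{-6}$.

Thus \eqref{transfer} holds and all rounds are typical, except with probability at most $L^{-6}+12/L<1/10$. Assume that this is so, and suppose that some phase completes all $3L$ rounds without finding $q$. We derive a contradiction.

\emph{The sets stay large.} A fresh point in $Y_j\setminus Y_{j+1}$ was either rejected or is counted in Lemma \ref{trim}(a). By (T1) and (T2),
$$\mu(Y_j\setminus Y_{j+1})\le L\delta+4z/L^2+2\eta\le7z/L^2.$$
Hence $\mu(Y_j)\ge z-2\eta-21z/L>\delta$ for all $j\le3L$. Since $|p|\ge1$, the minimality of $s_j$ now gives
\begin{equation}\label{lower}
\mu(Y_j\cap\{|p|\ge s_j\})\ge\delta\qquad(0\le j\le3L).
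\end{equation}
In the other direction, Lemma \ref{trim}(b), (T3) and $s_j\ge1$ give
\begin{equation}\label{upper}
\nu(Y_{j+1}\cap\{|p|\ge u\})\le L^9z\,(s_j/u)^{2k}\qquad(u>0,\ 0\le j<3L).
\end{equation}

\emph{The scale cannot keep dropping.} By \eqref{upper} and \eqref{transfer}, we have $\mu(Y_{j+1}\cap\{|p|\ge L^7s_j\})\le z/L^5+2\eta\le\delta/2$. Together with \eqref{lower}, this shows that each set
$$E_j=\{x:s_{j+1}\le|p(x)|<L^7s_j\},\qquad0\le j<3L,$$
has measure at least $\delta/2\ge\eta$.

Suppose that $s_{j+1}\le s_j/(2L^7)$ for every $j<3L$. Then on $E_{j+2}$ we have $|p|<L^7s_{j+2}\le s_{j+1}/2$, while on $E_j$ we have $|p|\ge s_{j+1}$. So $E_0,E_2,E_4,\dots$ are more than $L$ sets as in Theorem \ref{scales}, contrary to the choice of $L$. We can therefore fix $j<3L$ with $s_{j+1}>s_j/(2L^7)$.

\emph{The linear program is feasible.} For this $j$, let $q=p/s_{j+1}$. By \eqref{upper},
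$$\nu(Y_{j+1}\cap\{|q|\ge u\})\le L^9(2L^7/u)^{2k}\le(L^{12}/u)^{2k}.$$
Only examples with $y\ne f(x)$ have $yq<0$, and they form at most an $\eta$ fraction of $S$. Thus
$$\E_S\big[\mathbf 1_{Y_{j+1}}(-yq)_+\big]\le\int_0^\infty\min\big(\eta,(L^{12}/u)^{2k}\big)\,du\le2L^{12}\eta^{1-\frac1{2k}}=V.$$
By \eqref{lower} and \eqref{transfer}, at least a $\delta-3\eta$ fraction of the examples are correctly labeled, lie in $Y_{j+1}$, and have $|q|\ge1$. Hence
$$\E_S\big[\mathbf 1_{Y_{j+1}}\min(yq,1)\big]\ge\delta-3\eta-V\ge\delta/2.$$
So $q$ satisfies \eqref{lp}, and round $j$ would have ended the phase. This is the desired contradiction. \qed

\medskip
\noindent\textbf{Remark:} The noise rate need not be known. Given $\epsilon>0$, run the algorithm on one sample for each of the guesses $\epsilon,2\epsilon,4\epsilon,\dots$, and return the hypothesis that disagrees with the fewest labels. Some guess is within a factor of two above $\max(\eta,\epsilon)$, and all the hypotheses lie in the class $\mathcal C$ for the smallest guess. The winner therefore has error $O((\eta+\epsilon)^{1-c})$, and the time is $\poly(n,1/\epsilon)$.

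\subsection{Discussion}
Theorems \ref{scales} and \ref{test} lose only polylogarithmic factors. The factor $\eta^{-1/(2k)}$ enters through the Trimming Lemma, which sees $2k$ moments at a cost of $n^{O(kd)}$. Can the error be reduced to $\eta\cdot\poly\log(1/\eta)$ in polynomial time? Our argument would need a region with a cheap description that keeps the tail bounds of Theorem \ref{test}.

We also do not know whether the guarantee of Theorem \ref{learn} can be met by a hypothesis that is itself a degree-$d$ PTF. The algorithm uses a separate polynomial in each phase, and it is not clear how to combine them into one.

\appendix

\section{Fourier Analysis}\label{fourier}
For $-1\le\rho\le1$, the noise operator is $T_\rho g(x)=\E g(x_1\xi_1,\dots,x_n\xi_n)$, where the $\xi_i$ are independent signs with mean $\rho$. It multiplies the Fourier coefficient $\hat g(S)$ by $\rho^{|S|}$.

\begin{fact}[Hypercontractivity]\label{hyper}
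For $r\ge1$ we have $\|T_\rho g\|_r\le\|g\|_{1+\rho^2(r-1)}$. Consequently $\langle\mathbf 1_E,T_\rho\mathbf 1_E\rangle\le\mu(E)^{2/(1+|\rho|)}$.
\end{fact}

\begin{proof}
For $\rho\ge0$ the first statement is Bonami's theorem \cite[Chapter 10]{OD}. For $\rho<0$, use $T_\rho g(x)=T_{-\rho}g(-x)$. For the second statement, the Fourier expansion gives $\langle g,T_\rho g\rangle\le\|T_{\sqrt{|\rho|}}\,g\|_2^2\le\|g\|_{1+|\rho|}^2$.
\end{proof}

\begin{fact}\label{mgf}
Let $\rho$ be the average of $m$ independent uniform signs, and let $\lambda\ge0$. Then $\E e^{\lambda|\rho|}\le2e^{\lambda^2/(2m)}$. If $\lambda\le m/4$, then $\E e^{\lambda\rho^2}\le\sqrt2$.
\end{fact}

\begin{proof}
We have $\E e^{t\rho}=\cosh(t/m)^m\le e^{t^2/(2m)}$ for all real $t$, which gives the first bound. If $\gamma$ is an independent standard Gaussian, then
$$\E e^{\lambda\rho^2}=\E e^{\sqrt{2\lambda}\,\gamma\rho}\le\E e^{\lambda\gamma^2/m}=(1-2\lambda/m)^{-1/2}.\qedhere$$
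\end{proof}

\section{Weights and sample size}

\begin{lem}\label{weights}
Every degree-$d$ PTF $f$ on $\cube^n$ equals $\sgn(p)$ for some $p$ of degree at most $d$ with $1\le|p|\le N\cdot N!$, where $N=N(n)$.
\end{lem}

\begin{proof}
The coefficient vectors of the polynomials with $fp\ge1$ on the cube form a nonempty polyhedron that contains no line. It therefore has a vertex, which solves a nonsingular $N\times N$ system with all entries $\pm1$. By Cramer's rule, its coordinates are at most $N!$ in absolute value.
\end{proof}

\begin{lem}\label{vc}
For some $M=O((n^{kd}/\eta)^{O(1)})$, and for every larger $M$, the following holds with probability at least $1-L^{-6}$. Every $E\in\mathcal C$ contains a $\mu(E)\pm\eta$ fraction of $M$ independent uniform points.
\end{lem}

\begin{proof}
Put $D=(n+1)^{2kd}$. PTFs of degree at most $2kd$ have VC dimension at most $D$, so they induce at most $(M+1)^D$ patterns on any $M$ points. There are $L^{O(L^6)}$ circuit shapes. Hence $\mathcal C$ induces at most $\Pi=L^{O(L^6)}(M+1)^{DL^6}$ patterns. The Vapnik--Chervonenkis inequality \cite[Theorem 12.5]{DGL} bounds the failure probability by $8\Pi e^{-M\eta^2/32}$. Since $L$ is polylogarithmic in $1/\eta$, this is at most $L^{-6}$ for $M$ of the stated size.
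\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABPSS} P. Amireddy, A. R. Behera, M. Paraashar, S. Srinivasan and M. Sudan, Local correction of linear functions over the Boolean cube, STOC 2024.
\bibitem{AK} B. Awerbuch and R. Kleinberg, Online linear optimization and adaptive routing, J. Comput. System Sci. 74 (2008).
\bibitem{BSS} M. Bafna, S. Srinivasan and M. Sudan, Local decoding and testing of polynomials over grids, Random Structures Algorithms 57 (2020).
\bibitem{BFKV} A. Blum, A. Frieze, R. Kannan and S. Vempala, A polynomial-time algorithm for learning noisy linear threshold functions, Algorithmica 22 (1998).
\bibitem{BEK} N. Bshouty, N. Eiron and E. Kushilevitz, PAC learning with nasty noise, Theoret. Comput. Sci. 288 (2002).
\bibitem{CKSV} G. Chandrasekaran, A. Klivans, K. Stavropoulos and A. Vasilyan, A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube, preprint, 2025.
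\bibitem{DDFS} A. De, I. Diakonikolas, V. Feldman and R. Servedio, Nearly optimal solutions for the Chow parameters problem and low-weight approximation of halfspaces, J. ACM 61 (2014).
\bibitem{DGL} L. Devroye, L. Gy\"orfi and G. Lugosi, \emph{A Probabilistic Theory of Pattern Recognition}, Springer, 1996.
\bibitem{DK} I. Diakonikolas and D. Kane, Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications), STOC 2019; arXiv:1811.03491.
\bibitem{DKKLZ} I. Diakonikolas, D. Kane, V. Kontonis, S. Liu and N. Zarifis, Super non-singular decompositions of polynomials and their application to robustly learning low-degree PTFs, STOC 2024.
\bibitem{DKS} I. Diakonikolas, D. Kane and A. Stewart, Learning geometric concepts with nasty noise, STOC 2018; arXiv:1707.01242.
\bibitem{DV} J. Dunagan and S. Vempala, Optimal outlier removal in high-dimensional spaces, J. Comput. System Sci. 68 (2004).
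\bibitem{GSSV} S. Goel, A. Shetty, K. Stavropoulos and A. Vasilyan, Tolerant algorithms for learning with arbitrary covariate shift, NeurIPS 2024.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver, \emph{Geometric Algorithms and Combinatorial Optimization}, Springer, 1988.
\bibitem{KKMS} A. Kalai, A. Klivans, Y. Mansour and R. Servedio, Agnostically learning halfspaces, SIAM J. Comput. 37 (2008).
\bibitem{KL} M. Kearns and M. Li, Learning in the presence of malicious errors, SIAM J. Comput. 22 (1993).
\bibitem{KMW} H. W. Kim, C. Maldonado and J. Wellens, On graphs and the Gotsman--Linial conjecture for $d=2$, arXiv:1709.06650.
\bibitem{KLS} A. Klivans, P. Long and R. Servedio, Learning halfspaces with malicious noise, J. Mach. Learn. Res. 10 (2009).
\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.
\bibitem{OAI} OpenAI, Average sensitivity of polynomial threshold functions, preprint, September 2026.
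\bibitem{Peres} Y. Peres, Noise stability of weighted majority, preprint, 2004.
\end{thebibliography}

\end{document}
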